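\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{longtable}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gap}{gap}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Quantum spin glasses in a transverse field]{A spectral criterion for fast mixing and Gibbs state preparation of quantum spin glasses in a transverse field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study $n$ qubits in a transverse field of strength at least $\Gamma$, coupled by a classical potential whose Hessian has operator norm at most $\kappa$.
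  This class contains the quantum Sherrington-Kirkpatrick and mixed $p$-spin glasses, whose interactions are not summable.
  If either $\kappa\beta$ or $\kappa/\Gamma$ is smaller than an absolute constant, we prove that the worldline dynamics of path integral Monte Carlo has relaxation time at most $12$, uniformly in the size, the temperature and the longitudinal fields.
  In this region, which reaches zero temperature, the Gibbs state can thus be sampled and prepared in polynomial time.
  We also show that the Hamiltonian has a gap of at least $2\Gamma-4\sqrt2\kappa$.
  The proofs rest on an a priori bound for the imaginary time evolution, in which the damping due to the transverse field competes with the operator norm of the interaction.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}
\label{s:1}

A Gibbs sampler is a dynamics, classical or quantum, whose stationary state describes a given Hamiltonian $H$ at inverse temperature $\beta$.
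It yields an efficient algorithm when its relaxation time grows at most polynomially with the number $n$ of particles.
The basic problem is to find conditions on $H$ and $\beta$ under which this happens.

For weakly interacting systems, one can compare with a non-interacting evolution.
In the formulation of Bertini, De Sole, Posta, and Presilla \cite{BDPP}, which adapts \cite[Ch.~I]{Li} to qudits and fermions, one introduces local derivatives that intertwine with the non-interacting generator.
The derivative at a site is then damped by the dynamics of that site, it is not amplified by the dynamics of the other sites, and the interaction enters only through a commutator.
Criteria of this type give fast mixing of quantum Gibbs samplers at high temperature, on lattices \cite{RFA} and for all-to-all interactions \cite{Be,BD}.

All these criteria require that the absolute values of the couplings at a site have a bounded sum.
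In a mean field spin glass this sum is at least of order $\sqrt n$, and only temperatures diverging with $n$ are covered.
Mixing at constant temperature for quantum spin glasses and for the Sachdev-Ye-Kitaev model is accordingly singled out in \cite{Be} as the main open direction.
The Sachdev-Ye-Kitaev model has since been treated in \cite{CZZ}.
Spin glasses present a further difficulty, because the field felt by a single spin is not bounded uniformly in $n$.

We solve this problem for spin glasses in a transverse field, that is for
\begin{equation*}
  H=V(Z_1,\dots,Z_n)-\sum_{k=1}^n\Gamma_kX_k,
\end{equation*}
where $X_k,Z_k$ are Pauli matrices and $V$ is a classical potential.
The standard sampler for these models is path integral Monte Carlo with heat bath updates of the worldlines \cite{KRSZ}.
Bounds on the convergence of path integral Monte Carlo are known for ferromagnets on trees \cite{MaWo}, in one dimension \cite{CH}, and under a Dobrushin condition \cite{CS}.
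Ferromagnets on general graphs also admit polynomial time algorithms \cite{BG}.
For the Sherrington-Kirkpatrick (SK) model, the result of \cite{CS} requires $\beta=O(n^{-1/2})$.

For classical spin glasses, summability has been replaced by a bound on an operator norm, first for two-body interactions \cite{BB,EKZ} and then for mixed $p$-spin models \cite{ABXY,AJKPV}.
To our knowledge, the results for their transverse field versions concern equilibrium.
In the quantum SK model, replica symmetry is broken at low temperature and weak field \cite{LMRW}.
It holds at high temperature \cite{LRRS} and, as recently shown by Manai and Warzel \cite{MW} through correlation inequalities, at every temperature when the field is strong.

Our only assumption on $V$ is that its Hessian has operator norm at most $\kappa$.
Setting $\Gamma=\min_k\Gamma_k$, we show that the worldline dynamics has a bounded relaxation time when $22\kappa\beta\le1$ and, at every temperature, when $\Gamma\geq40\kappa$.
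We deduce polynomial time algorithms that sample the Gibbs state, approximate the partition function, and prepare the Gibbs state on a quantum computer.
The same estimates give a gap for $H$ and the concentration of the replica overlap, for multi-spin interactions and arbitrary longitudinal fields.
The region of parameters is optimal up to the values of the constants.

The starting point is that the transverse field generates, in imaginary time, a non-interacting dissipative dynamics.
We apply the scheme of \cite{BDPP} to $e^{-tH}$ with two changes.
The sum of the local derivatives is replaced by the largest eigenvalue of a matrix of second derivatives, which detects the cancellations among the couplings.
Moreover, as $e^{-tH}$ is not Markovian, these derivatives are taken in a multiplicative sense, so that they do not see the local fields at all.
The main step is to prove that the dynamics of one site still does not amplify this nonlinear quantity.

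Two questions are left open.
Our proofs use that $e^{-tH}$ has positive entries, so they do not apply to spin glasses with a sign problem, such as those with Heisenberg couplings.
In addition, our quantum algorithm is built on the classical sampler, and we do not bound the gap of the Lindblad generators considered in \cite{RFA,Be,BD}.

\bigskip
\noindent
{\bf Frequently used notation}

\begin{longtable}{ll}
  $\Omega$ & the cube $\{-1,1\}^n$\\
  $x^k$, $x^{kl}$ & $x$ modified at site $k$, at sites $k$ and $l$\\
  $\mc X$, $K_s$ & transverse field operator and its semigroup \eqref{eq:X}\\
  $\Gamma$ & smallest transverse field\\
  $\kappa$ & bound on the Hessian of $V$ \eqref{eq:kappa}\\
  $\rho_\beta$, $\nu_\beta$ & Gibbs state and its diagonal\\
  $L$, $\delta$ & number of time slices and their spacing $\beta/L$\\
  $\pi$ & path measure \eqref{eq:pi}\\
  $A_j$ & arcs of the time circle\\
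  $C^u$, $\Lambda(u)$ & cross-ratio matrix and its largest eigenvalue \eqref{eq:C}\\
  $\|\cdot\|$, $\circ$ & operator norm and entrywise product of matrices
\end{longtable}

\section{Transverse field systems: results}
\label{s:2}

Let $n\geq2$ and $\Omega=\{-1,1\}^n$.
We identify the Hilbert space of $n$ qubits with the functions on $\Omega$.
Then $Z_k$ is the multiplication by $x_k$ and $X_kf(x)=f(x^k)$, where $x^k$ is obtained from $x$ by flipping the $k$-th spin.
For a probability $\mu$ on a product space, $\Var_k(f)$ is the variance of $f$ conditioned on all coordinates but the $k$-th one.

\subsection{Unperturbed dynamics}

Given $\Gamma_1,\dots,\Gamma_n>0$, set
\begin{equation}\label{eq:X}
  \mc X:=\sum_{k=1}^n\Gamma_kX_k,\qquad K_s:=e^{s\mc X},\qquad \Gamma:=\min_k\Gamma_k .
\end{equation}
The operator $\mc L_0=\mc X-\sum_k\Gamma_k$ generates independent spin flips and has spectral gap $2\Gamma$.
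The derivatives $\partial_kf(x):=x_k[f(x)-f(x^k)]/2$ satisfy the intertwining relation
\begin{equation}\label{eq:itw}
  \partial_k\mc L_0-\mc L_0\partial_k=-2\Gamma_k\partial_k .
\end{equation}

\subsection{Interacting Hamiltonian}

Let $V\colon\Omega\to\bb R$, regarded also as a multiplication operator, and $H:=V-\mc X$.
The Hessian $\nabla^2V(x):=(\partial_k\partial_lV(x))_{k,l}$ is a symmetric matrix with zero diagonal.
Throughout the paper $\kappa>0$ is a number such that
\begin{equation}\label{eq:kappa}
  \max_{x\in\Omega}\|\nabla^2V(x)\|\le\kappa .
\end{equation}
Longitudinal fields are linear terms in $V$ and are not restricted by \eqref{eq:kappa}.
We write $\rho_\beta:=e^{-\beta H}/\tr e^{-\beta H}$.
Its diagonal $\nu_\beta(x):=\rho_\beta(x,x)$ is the law of a measurement of $Z_1,\dots,Z_n$.
By the Perron-Frobenius theorem $H$ has a unique ground state $\psi>0$, and $\gap(H)$ is the difference between its two lowest eigenvalues.

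\subsection{Worldline dynamics}

Fix an integer $L\geq3$ and set $\delta:=\beta/L$.
A \emph{path} is a family $\omega=(\omega_t)_{t\in\bb Z_L}$ of \emph{slices} $\omega_t\in\Omega$.
Given arbitrary $h_t\in\bb R^n$, $t\in\bb Z_L$, we consider the probability
\begin{equation}\label{eq:pi}
  \pi(\omega)\propto\prod_{t\in\bb Z_L}e^{-\delta V(\omega_t)+h_t\cdot\omega_t}\,K_\delta(\omega_t,\omega_{t+1}).
\end{equation}
For $h=0$ this is the Trotter approximation of the path integral for $\tr e^{-\beta H}$.

We cover the circle $\bb Z_L$ by $m$ arcs.
If $22\kappa\beta\le1$, we take $m:=1$ and $A_0:=\bb Z_L$.
Otherwise we take $m:=\lceil44\kappa\beta\rceil\geq3$, assume that $m$ divides $L$, and set
\begin{equation*}
  t_j:=jL/m,\qquad A_j:=\{t\colon t_{j-1}<t<t_{j+1}\},\qquad j\in\bb Z_m .
\end{equation*}
The \emph{segment} $(k,j)$ is the family of spins $(\omega_{t,k})_{t\in A_j}$.
In the \emph{worldline dynamics} each of the $nm$ segments is resampled at rate one according to $\pi$ conditioned on all the other spins.
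This conditional law is a one-dimensional Ising model, which is sampled exactly by transfer matrices.
Denoting the corresponding variance by $\Var_{k,j}$, the Dirichlet form of the dynamics is $\sum_{k,j}\pi(\Var_{k,j}F)$.

\subsection{Main results}

We begin with the Hamiltonian.

\begin{theorem}\label{thm1}
  Assume \eqref{eq:kappa}. Then $\gap(H)\geq2\Gamma-4\sqrt2\,\kappa$.
\end{theorem}

The bound has the form of the rate in \cite{BDPP}: the unperturbed gap minus the strength of the perturbation.
The usual stability theorems for the gap, see e.g.\ \cite{BDL,Ya}, measure this strength by a sum of absolute values.

The next theorem is our main result.
It holds under the condition
\begin{equation}\label{eq:cond}
  22\,\kappa\beta\le1\qquad\text{or}\qquad\Gamma\geq40\,\kappa .
\end{equation}

\begin{theorem}\label{thm2}
  Assume \eqref{eq:kappa} and \eqref{eq:cond}.
  Let $L\geq\max\{3,200\kappa\beta\}$ be a multiple of $m$.
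  Then, for any $(h_t)$ and any real function $F$ of the path,
  \begin{equation*}
    \Var_\pi(F)\le12\sum_{k=1}^n\sum_{j\in\bb Z_m}\pi(\Var_{k,j}F).
  \end{equation*}
\end{theorem}

Thus the relaxation time is at most $12$, uniformly in $n$, $\beta$, $L$, and the fields.
As a consequence, there is no spin glass order in the region \eqref{eq:cond}.

\begin{corollary}\label{cor}
  Assume \eqref{eq:kappa} and \eqref{eq:cond}.
  Then $\Var_{\nu_\beta}(f)\le12\sum_k\nu_\beta(\Var_kf)$ for any $f\colon\Omega\to\bb R$.
  The overlap $x\cdot x'/n$ of two independent samples of $\nu_\beta$ has variance at most $24/n$.
  If $\Gamma\geq40\kappa$, both statements hold also for the ground state measure $\nu_\infty\propto\psi^2$.
\end{corollary}

We finally state the algorithmic consequences.
As usual, real numbers are handled with polynomially many bits.

\begin{theorem}\label{thm3}
  Assume \eqref{eq:kappa} and \eqref{eq:cond}.
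  Let $N\geq2$ be an upper bound for $\max|V|$, $\kappa$, $\beta^{\pm1}$, $\Gamma_k^{\pm1}$, and the time needed to evaluate $V$.
  For each $\epsilon\in(0,1)$, in time polynomial in $n$, $N$, and $1/\epsilon$,
  \begin{enumerate}[(i)]
  \item a classical randomized algorithm samples $\nu_\beta$ within total variation distance $\epsilon$;
  \item a classical randomized algorithm computes $\tr e^{-\beta H}$ within relative error $\epsilon$, with probability at least $3/4$;
  \item a quantum algorithm prepares $\rho_\beta$ within trace distance $\epsilon$.
  \end{enumerate}
\end{theorem}

Let us describe the proofs and the origin of their ingredients.
By \eqref{eq:itw}, the unperturbed evolution damps second derivatives at rate $4\Gamma$.
Proposition~\ref{pro:apriori} shows that almost the same rate holds for a multiplicative Hessian, while $V$ increases it at a rate of order $\kappa$.
This is the analogue of the a priori bound in \cite{BDPP}, with a convexity argument in the role of accretivity.
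Propagating a concavity bound along a Trotter product goes back to Brascamp and Lieb \cite{BL}.
The threshold $\Lambda\le1$ appearing below is the condition on the Hessian in the theory of log-concave polynomials \cite{ALOV,BH}.

The a priori bound is converted into Poincar\'e inequalities by the Bochner method of \cite{BCDP}, which has recently been applied to classical spin glasses and vector spins \cite{Wa,BLO,LL}.
This gives Theorem~\ref{thm1} and the decorrelation of distant slices.
A short arc is a high temperature system and is treated by the same method, in the spirit of these classical results.
The arcs are then glued by the argument on projections of \cite{FNW}.

\section{Transverse field systems: proofs}
\label{s:3}

We use two theorems of Schur on entrywise products, see \cite[Ch.~5]{HJ}.
The first is that $P\circ Q\geq0$ if $P,Q\geq0$, and the second is that $\|P\circ Q\|\le\|P\|\|Q\|$.
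In particular, the matrix with entries $e^{P_{kl}}-1$ has norm at most $e^{\|P\|}-1$.

\subsection{A priori bound}

For $u\colon\Omega\to(0,\infty)$ define the symmetric matrix $C^u(x)$, with zero diagonal, and the number $\Lambda(u)\geq0$ by
\begin{equation}\label{eq:C}
  C^u_{kl}(x):=\frac{u(x)\,u(x^{kl})}{u(x^k)\,u(x^l)}-1\quad(k\neq l),
  \qquad
  \Lambda(u):=\max_{x\in\Omega}\lambda_{\max}\big(C^u(x)\big).
\end{equation}
The matrix $C^u$ does not change if $u$ is multiplied by a positive function of a single spin.
In particular, $\Lambda(u)=0$ when $u$ is a product of such functions.

We first consider the dynamics of one site.

\begin{lemma}\label{lem:site}
  Let $\lambda_1,\dots,\lambda_n\in(0,1]$ and assume $C^u(x)\le\diag(\lambda_1,\dots,\lambda_n)$ for all $x\in\Omega$.
  Fix a site $i$ and $\epsilon\in(0,1)$.
  Then $u':=u+\epsilon X_iu$ satisfies the same bound with $\lambda_i$ replaced by
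  \begin{equation*}
    \lambda_i':=\frac{\lambda_i}{1+4\epsilon\sqrt{1-\lambda_i/2}}
  \end{equation*}
  and the other $\lambda_k$ unchanged.
\end{lemma}

\begin{proof}
  Write $x=(a,z)$, where $a=x_i$ and $z$ collects the other spins.
  In this proof $k,l$ range over the sites different from $i$.
  Fix $z$ and real numbers $(w_k)$, and set
  \begin{gather*}
    r_k(a):=\frac{u(a,z^k)}{u(a,z)},\qquad r_{kl}(a):=\frac{u(a,z^{kl})}{u(a,z)},\qquad \phi(a):=\sum_kw_kr_k(a),\\
    q(a):=\phi(a)^2-\sum_k(1-\lambda_k)w_k^2r_k(a)^2-\sum_{k\neq l}w_kw_lr_{kl}(a).
  \end{gather*}
  At the point $(a,z)$ we have $C^u_{kl}=r_{kl}(a)/[r_k(a)r_l(a)]-1$ and $C^u_{ik}=r_k(-a)/r_k(a)-1$.
  Hence the quadratic form of $\diag(\lambda)-C^u(a,z)$, evaluated on the vector with components $v_k=w_kr_k(a)$ and $v_i=t$, equals
  \begin{equation*}
    q(a)-2t\,[\phi(-a)-\phi(a)]+\lambda_it^2 .
  \end{equation*}
  Every vector is of this form.
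  Minimizing over $t$, we see that the assumption is equivalent to
  \begin{equation}\label{eq:schur}
    \lambda_i\,q(a)\geq\Delta^2,\qquad\Delta:=\phi(1)-\phi(-1),
  \end{equation}
  for all $a$, $z$, and $(w_k)$.
  Note that $q$ does not depend on $\lambda_i$.

  We mark with a prime the corresponding quantities for $u'$, and set $p_a:=\epsilon u(-a,z)/u'(a,z)$.
  Then $r_k'(a)=(1-p_a)r_k(a)+p_ar_k(-a)$, and the same formula holds for $r_{kl}'$ and $\phi'$.
  Therefore $\Delta'=(1-p_1-p_{-1})\Delta$ and
  \begin{equation*}
    \phi'(a)^2=(1-p_a)\phi(a)^2+p_a\phi(-a)^2-p_a(1-p_a)\Delta^2 .
  \end{equation*}
  The second term in $q$ is a concave function of $(r_k)$, because $\lambda_k\le1$, and the third one is linear in $(r_{kl})$.
  Using \eqref{eq:schur} for both $a$ and $-a$, we obtain
  \begin{equation*}
    q'(a)\geq(1-p_a)q(a)+p_aq(-a)-p_a(1-p_a)\Delta^2\geq\frac{1-\lambda_ip_a(1-p_a)}{\lambda_i}\,\Delta^2 .
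  \end{equation*}
  Let $r:=u(-a,z)/u(a,z)$, so that $p_a=\epsilon r/(1+\epsilon r)$ and $p_{-a}=\epsilon/(r+\epsilon)$.
  Then
  \begin{align*}
    \frac{(1-p_1-p_{-1})^2}{1-\lambda_ip_a(1-p_a)}
    &=\frac{(1-\epsilon^2)^2}{(1+\epsilon/r)^2\,[1+(2-\lambda_i)\epsilon r+\epsilon^2r^2]}\\
    &\le\frac1{1+\epsilon\,[2/r+(2-\lambda_i)r]}
    \le\frac1{1+4\epsilon\sqrt{1-\lambda_i/2}} .
  \end{align*}
  Hence $\lambda_i'q'(a)\geq(\Delta')^2$, which is \eqref{eq:schur} for $u'$ and $\lambda_i'$.
\end{proof}

The last bound is uniform in $r$.
This is the reason why large local fields play no role.

\begin{proposition}\label{pro:apriori}
  Let $u\colon\Omega\to(0,\infty)$ and $s\geq0$.
  \begin{enumerate}[(i)]
  \item If $\Lambda(u)\le\lambda$ with $\lambda\in(0,1]$, then
    \begin{equation*}
      \Lambda(K_su)\le\frac{\lambda}{1+4\sqrt{1-\lambda/2}\,\tanh(s\Gamma)} .
    \end{equation*}
  \item Under \eqref{eq:kappa}, $1+\Lambda(e^{-sV}u)\le e^{4\kappa s}\,(1+\Lambda(u))$.
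  \end{enumerate}
\end{proposition}

\begin{proof}
  The operator $K_s$ is a multiple of $\prod_i(1+\tanh(s\Gamma_i)X_i)$.
  Item (i) follows by applying Lemma~\ref{lem:site} once at each site.

  To prove (ii), fix $x$ and let $W$ be the matrix with entries $\exp\{-4sx_kx_l\partial_k\partial_lV(x)\}-1$.
  It has zero diagonal and $\|W\|\le b:=e^{4\kappa s}-1$.
  By definition \eqref{eq:C},
  \begin{equation*}
    C^{e^{-sV}u}(x)=C^u(x)+W+C^u(x)\circ W .
  \end{equation*}
  The matrix $P:=\Lambda(u)I-C^u(x)$ is positive semidefinite, and its diagonal entries equal $\Lambda(u)$.
  Since $P\circ(W+bI)\geq0$, we have $C^u(x)\circ W=-P\circ W\le b\Lambda(u)I$.
  Thus $\Lambda(e^{-sV}u)\le\Lambda(u)+b+b\Lambda(u)$.
\end{proof}

\subsection{Spectral gap of the Hamiltonian}

The Bochner method relies on two elementary facts.
First, if $\mc Q\geq0$ is self-adjoint in $L^2(\mu)$, its kernel consists of the constants, and $\mc Q^2\geq\gamma\mc Q$, then $\gamma\Var_\mu(f)\le\mu(f\mc Qf)$.
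Second, for real numbers $f_{ab}$ attached to the corners of a square,
\begin{equation}\label{eq:square}
  \sum_{a,b\in\{0,1\}}(f_{1-a,b}-f_{ab})(f_{a,1-b}-f_{ab})=(f_{00}-f_{10}-f_{01}+f_{11})^2\geq0 .
\end{equation}

\begin{lemma}\label{lem:prod}
  Let $u,v\colon\Omega\to(0,\infty)$ satisfy $\Lambda(u),\Lambda(v)\le\lambda<1$, and let $\mu$ be the probability proportional to $uv$.
  Then, for any $f\colon\Omega\to\bb R$,
  \begin{equation*}
    4\Gamma(1-\lambda)\Var_\mu(f)\le\mc E_{u,v}(f):=\sum_x\mu(x)\sum_k\Gamma_k\frac{u(x^k)}{u(x)}\,[f(x^k)-f(x)]^2 .
  \end{equation*}
\end{lemma}

\begin{proof}
  Set
  \begin{equation*}
    r_k(x):=\Gamma_k\frac{u(x^k)}{u(x)},\quad s_k(x):=\Gamma_k\frac{v(x^k)}{v(x)},\quad c_k:=r_k+s_k,\quad g_k(x):=f(x^k)-f(x).
  \end{equation*}
  Since $\mu(x)r_k(x)=\mu(x^k)s_k(x^k)$, the generator $\mc Gf:=\sum_kc_kg_k$ is reversible with respect to $\mu$.
  Its Dirichlet form is $\frac12\sum_k\mu(c_kg_k^2)=\mc E_{u,v}(f)$.

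  For $k\neq l$, the weight $\mu\,[c_kc_l+r_kr_lC^u_{kl}+s_ks_lC^v_{kl}]$ is a positive multiple of
  \begin{equation*}
    u(x^{kl})v(x)+u(x)v(x^{kl})+u(x^k)v(x^l)+u(x^l)v(x^k),
  \end{equation*}
  which is invariant under the flips at $k$ and at $l$.
  By \eqref{eq:square}, the sum of $g_kg_l$ against this weight is nonnegative.
  Summing over $k\neq l$ and using the assumption,
  \begin{equation*}
    \sum_{k\neq l}\mu(c_kc_lg_kg_l)\geq-\lambda\sum_k\mu\big((r_k^2+s_k^2)g_k^2\big)\geq-\lambda\sum_k\mu(c_k^2g_k^2).
  \end{equation*}
  The function $\mu c_kg_k^2$ is invariant under the flip at $k$, and $c_k(x)+c_k(x^k)\geq4\Gamma$.
  Hence $\mu(c_k^2g_k^2)\geq2\Gamma\mu(c_kg_k^2)$, and
  \begin{equation*}
    \mu\big((\mc Gf)^2\big)\geq(1-\lambda)\sum_k\mu(c_k^2g_k^2)\geq4\Gamma(1-\lambda)\,\mc E_{u,v}(f).
  \end{equation*}
  This is the inequality $\mc Q^2\geq4\Gamma(1-\lambda)\mc Q$ for $\mc Q=-\mc G$.
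\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
  We may assume that $\lambda:=2\sqrt2\kappa/\Gamma<1$.
  Then $(1+\lambda)^2<8-4\lambda$, that is
  \begin{equation*}
    \kappa(1+\lambda)<\Gamma\lambda\sqrt{1-\lambda/2}.
  \end{equation*}
  Expanding the two bounds of Proposition~\ref{pro:apriori} to first order in $s$, we deduce that for all small $s>0$ the operator $e^{-sV}K_s$ preserves the condition $\Lambda\le\lambda$.
  The constant function $1$ satisfies this condition, and $\Lambda$ is continuous and scale invariant.
  The Lie product formula thus gives $\Lambda(e^{-tH}1)\le\lambda$, and letting $t\to\infty$ we get $\Lambda(\psi)\le\lambda$.

  Normalize $\psi$ and let $E_0$ be its eigenvalue.
  The eigenvalue equation gives $\mc E_{\psi,\psi}(f)=2\langle f\psi,(H-E_0)f\psi\rangle$.
  Lemma~\ref{lem:prod} with $u=v=\psi$ then yields $\gap(H)\geq2\Gamma(1-\lambda)$.
\end{proof}

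\subsection{Perturbative criterion for the worldline dynamics}

We start with a Poincar\'e inequality for spins with values in arbitrary finite sets, which we will apply to the segments of one arc.
Let $S=S_1\times\dots\times S_n$ be a product of finite sets.
Given $x,y\in S$, in the next lemma $x^k$ and $x^{kl}$ are obtained from $x$ by replacing the indicated coordinates with those of $y$.

\begin{lemma}\label{lem:static}
  Let $\mu>0$ be a probability on $S$.
  Let $C(x,y)$ be the matrix with zero diagonal and
  \begin{equation*}
    C_{kl}(x,y):=\frac{\mu(x)\mu(x^{kl})}{\mu(x^k)\mu(x^l)}-1,\qquad k\neq l .
  \end{equation*}
  If $\|C(x,y)\|\le1/5$ for all $x,y\in S$, then $\Var_\mu(f)\le4\sum_k\mu(\Var_kf)$.
\end{lemma}

\begin{proof}
  Let $Q_kf$ be the difference between $f$ and its conditional expectation given the coordinates other than $k$.
  Sample $x$ from $\mu$ and then, independently over $k$, sample $y_k$ from the conditional law of the $k$-th coordinate given the other coordinates of $x$.
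  Denote the expectation by $\bb E$ and set $g_k:=f(x^k)-f(x)$.
  Then
  \begin{equation*}
    \bb E\,g_k^2=2\mu\big((Q_kf)^2\big),\qquad\bb E\,g_kg_l=\mu(Q_kf\,Q_lf)\quad(k\neq l).
  \end{equation*}
  Let $\mu_k:=\sum_{y_k}\mu(x^k)$, $\mu_{kl}:=\sum_{y_k,y_l}\mu(x^{kl})$, and $\bar C(x):=\bb E[C(x,y)\,|\,x]$.
  The law of $(x,y_k,y_l)$ is $\mu(x)\mu(x^k)\mu(x^l)/(\mu_k\mu_l)$, and $1+\bar C_{kl}=\mu(x)\mu_{kl}/(\mu_k\mu_l)$.
  Multiplying this law by $(1+C_{kl}/2)/(1+\bar C_{kl})$ we thus obtain the weight
  \begin{equation*}
    \frac{\mu(x^k)\mu(x^l)+\mu(x)\mu(x^{kl})}{2\mu_{kl}} .
  \end{equation*}
  It is invariant under the exchange of $x_k$ with $y_k$, and under that of $x_l$ with $y_l$.
  By \eqref{eq:square}, the sum of $g_kg_l$ against it is nonnegative.
  Therefore
  \begin{equation*}
    \bb E\,g_kg_l\geq\bb E\,g_kg_lD_{kl},\qquad D_{kl}:=\frac{\bar C_{kl}-C_{kl}/2}{1+\bar C_{kl}} .
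  \end{equation*}
  Since $\|\bar C\|\le1/5$, expanding the denominator in entrywise powers gives $\|D\|\le\frac3{10}\cdot\frac54=\frac38$.
  Hence
  \begin{equation*}
    \sum_{k\neq l}\mu(Q_kf\,Q_lf)\geq-\frac34\sum_k\mu\big((Q_kf)^2\big).
  \end{equation*}
  As each $Q_k$ is an orthogonal projection, $\mc Q:=\sum_kQ_k$ satisfies $\mc Q^2\geq\mc Q/4$.
\end{proof}

For $A\subset\bb Z_L$, let $E_A$ and $\Var_A$ be the expectation and the variance with respect to $\pi$ conditioned on the slices outside $A$.

\begin{lemma}\label{lem:arc}
  Under \eqref{eq:kappa}, $\pi(\Var_{A_j}F)\le4\sum_k\pi(\Var_{k,j}F)$ for each $j$.
\end{lemma}

\begin{proof}
  Condition on the slices outside $A_j$, and let $S_k$ be the set of configurations of the segment $(k,j)$.
  The conditional law is proportional to $\exp\{-\delta\sum_{t\in A_j}V(\omega_t)\}$ times a product of functions of single segments.
  The latter cancel in $C$.
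  For two configurations $x=(x_t)$ and $y=(y_t)$ on $A_j$ we thus have
  \begin{equation*}
    1+C_{kl}(x,y)=\exp\Big\{-\delta\sum_{t\in A_j}(y_{t,k}-x_{t,k})\,\partial_k\partial_lV(x_t)\,(y_{t,l}-x_{t,l})\Big\}.
  \end{equation*}
  The matrix in the exponent has norm at most $4\kappa\delta|A_j|$.
  By the choice of $m$ we have $\delta|A_j|\le1/(22\kappa)$, so that $\|C(x,y)\|\le e^{2/11}-1<1/5$.
  Now apply Lemma~\ref{lem:static}.
\end{proof}

When $m=1$, this already proves Theorem~\ref{thm2}.
At lower temperatures we need the a priori bound.

\begin{lemma}\label{lem:dec}
  Under the assumptions of Theorem~\ref{thm2}, suppose that $22\kappa\beta>1$.
  Let $\pi'$ be the law $\pi$ conditioned on any values of the slices outside $A_j\cup A_{j+1}$.
  Then, for any $f\colon\Omega\to\bb R$,
  \begin{equation*}
    \Var_{\pi'}\big(\pi'(f(\omega_{t_{j+1}})\,|\,\omega_{t_j})\big)\le\frac19\Var_{\pi'}\big(f(\omega_{t_{j+1}})\big).
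  \end{equation*}
\end{lemma}

\begin{proof}
  Note that $\Gamma\geq40\kappa$ by \eqref{eq:cond}.
  Let $T_t$ be the multiplication by $e^{-\delta V(x)+h_t\cdot x}$.

  \medskip
  \noindent\emph{Step 1.}
  If $\Lambda(u)\le1/12$, then $\Lambda(T_tK_\delta u)\le1/12$.

  Set $\alpha:=\kappa\delta\le1/200$.
  Then $\tanh(\delta\Gamma)\geq\tanh(40\alpha)\geq39\alpha$.
  Proposition~\ref{pro:apriori}(i) gives $\Lambda(K_\delta u)\le\lambda_0:=[12(1+117\alpha)]^{-1}$.
  Moreover
  \begin{equation*}
    \log\frac{13/12}{1+\lambda_0}\geq\frac{1/12-\lambda_0}{13/12}=\frac{9\alpha}{1+117\alpha}\geq4\alpha .
  \end{equation*}
  The claim follows from Proposition~\ref{pro:apriori}(ii), since the factor $e^{h_t\cdot x}$ does not affect $\Lambda$.

  \medskip
  \noindent\emph{Step 2.}
  For $t_j\le t<t_{j+1}$ and any $f$,
  \begin{equation*}
    \Var_{\pi'}\big(\pi'(f(\omega_{t+1})\,|\,\omega_t)\big)\le e^{-11\Gamma\delta/3}\Var_{\pi'}\big(f(\omega_{t+1})\big).
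  \end{equation*}

  Let $a$ and $b$ be the prescribed slices at times $t_{j-1}$ and $t_{j+2}$, which coincide when $m=3$.
  The law of $(\omega_t,\omega_{t+1})$ is proportional to $v(x)K_\delta(x,y)u(y)$, where
  \begin{equation*}
    v:=T_tK_\delta\cdots T_{t_{j-1}+1}K_\delta\ind_a,\qquad u:=T_{t+1}K_\delta\cdots T_{t_{j+2}-1}K_\delta\ind_b .
  \end{equation*}
  The functions $K_\delta\ind_a$ and $K_\delta\ind_b$ are positive products of functions of one spin, so they have $\Lambda=0\le\lambda_0$.
  By Step 1 and its proof, $\Lambda(u),\Lambda(v)\le1/12$.
  For $s\in[0,\delta]$ set
  \begin{equation*}
    u_s:=K_{\delta-s}u,\qquad v_s:=K_sv,\qquad f_s:=\frac{K_{\delta-s}(fu)}{u_s},\qquad\mu_s:=\frac{u_sv_s}{\sum_xu_s(x)v_s(x)} .
  \end{equation*}
  By Proposition~\ref{pro:apriori}(i), $\Lambda(u_s),\Lambda(v_s)\le1/12$.
  Since $K_s$ is symmetric, neither the normalization of $\mu_s$ nor the mean $\mu_s(f_s)$ depends on $s$.
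  Furthermore,
  \begin{equation*}
    \frac d{ds}\sum_xv_su_sf_s^2=\sum_xv_s\big[\mc X(u_sf_s^2)-2f_s\mc X(u_sf_s)+f_s^2\mc Xu_s\big],
  \end{equation*}
  and the bracket equals $\sum_k\Gamma_ku_s(x^k)[f_s(x^k)-f_s(x)]^2$.
  By Lemma~\ref{lem:prod},
  \begin{equation*}
    \frac d{ds}\Var_{\mu_s}(f_s)=\mc E_{u_s,v_s}(f_s)\geq\frac{11}3\,\Gamma\,\Var_{\mu_s}(f_s).
  \end{equation*}
  Now $\mu_0$ and $\mu_\delta$ are the laws of $\omega_t$ and $\omega_{t+1}$, $f_\delta=f$, and $f_0$ is the conditional expectation in the claim.
  Integrating over $s$ proves Step 2.

  \medskip
  \noindent\emph{Conclusion.}
  Under $\pi'$ the slices form a Markov chain, so we can iterate Step 2 from $t_{j+1}$ down to $t_j$.
  Since $m<44\kappa\beta+1<66\kappa\beta$, the total exponent satisfies
  \begin{equation*}
    \frac{11}3\,\frac{\Gamma\beta}m\geq\frac{11}3\cdot\frac{40}{66}=\frac{20}9>\log9 .\qedhere
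  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
  It remains to consider the case $m\geq3$.
  The operators $Q_j:=1-E_{A_j}$ are orthogonal projections in $L^2(\pi)$.
  If $j$ and $j'$ are distinct and not neighbors in $\bb Z_m$, the slices in $A_j$ and those in $A_{j'}$ are conditionally independent given the remaining ones.
  Hence $Q_j$ and $Q_{j'}$ commute, and $Q_jQ_{j'}\geq0$.

  For neighboring arcs we work in $L^2(\pi')$, with $\pi'$ as in Lemma~\ref{lem:dec}.
  There $E_{A_j}$ projects onto the functions of the slices from $t_{j+1}$ on, and $E_{A_{j+1}}$ onto the functions of the slices up to $t_j$.
  By the Markov property and Lemma~\ref{lem:dec}, $\|E_{A_{j+1}}E_{A_j}\|\le1/3$ on functions with zero mean.
  For orthogonal projections one has $\|E+E'\|\le1+\|E'E\|$.
  Thus $Q_j+Q_{j+1}$ is at least $2/3$ on functions with zero mean, and it vanishes on the constants.
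  It follows that $(Q_j+Q_{j+1})^2\geq\frac23(Q_j+Q_{j+1})$, that is
  \begin{equation*}
    Q_jQ_{j+1}+Q_{j+1}Q_j\geq-\frac13(Q_j+Q_{j+1}).
  \end{equation*}
  Averaging over the conditioning, the same inequality holds in $L^2(\pi)$.

  Each arc has two neighbors, so $\mc Q:=\sum_jQ_j$ satisfies $\mc Q^2\geq\mc Q/3$.
  The arcs cover $\bb Z_L$, hence the kernel of $\mc Q$ consists of the constants.
  We deduce $\Var_\pi(F)\le3\sum_j\pi(\Var_{A_j}F)$ and conclude by Lemma~\ref{lem:arc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
  Apply Theorem~\ref{thm2} with $h=0$ and $F=f(\omega_0)$.
  Only the arc $A_0$ contributes.
  Let $\nu^L$ be the law of $\omega_0$.
  The expected conditional variance increases when we condition on fewer variables, so $\pi(\Var_{k,0}F)\le\nu^L(\Var_kf)$.
  By the Lie product formula $\nu^L\to\nu_\beta$ as $L\to\infty$, which proves the first statement.
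  The inequality tensorizes to $\nu_\beta\otimes\nu_\beta$, and each of the $2n$ conditional variances of the overlap is at most $n^{-2}$.
  The last statement follows by letting $\beta\to\infty$.
\end{proof}

\subsection{Sampling and state preparation}

\begin{proof}[Proof of Theorem~\ref{thm3}]
  In this proof, polynomial means polynomial in $n$, $N$, and $1/\epsilon$.

  \medskip
  \noindent\emph{Step 1.} Discretization.

  The matrix $G:=e^{-\delta V/2}K_\delta e^{-\delta V/2}$ is positive definite and has positive entries.
  If $\delta nN$ is small, Taylor's formula gives $\|G-e^{-\delta H}\|=O(\delta^2n^2N^2)$.
  Hence $G=e^{-\delta H'}$ with $\|H'-H\|=O(\delta n^2N^2)$.
  The logarithms of the partition functions of $H$ and $H'$ differ by at most $\beta\|H-H'\|$.
  For the Gibbs state $\rho'=G^L/\tr G^L$ of $H'$, Pinsker's inequality applied to the two relative entropies gives
  \begin{equation*}
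    \|\rho_\beta-\rho'\|_1^2\le\beta\tr\big[(\rho_\beta-\rho')(H'-H)\big]\le\beta\|H-H'\|\,\|\rho_\beta-\rho'\|_1 .
  \end{equation*}
  We can thus fix a polynomial $L$, multiple of $2m$ and as in Theorem~\ref{thm2}, such that both errors are at most $\epsilon/10$.
  From now on $\pi$ is the measure \eqref{eq:pi} with $h=0$.

  \medskip
  \noindent\emph{Step 2.} Sampling.

  Let $\pi_w$ be the law $\pi$ conditioned on prescribed values $w$ of an arbitrary set of spins.
  Sending the corresponding fields $h_{t,k}$ to $\pm\infty$, we see that Theorem~\ref{thm2} holds for $\pi_w$.
  The chain that resamples a uniformly chosen segment at each step then has nonnegative spectrum and gap at least $1/(12nm)$.
  From any initial path in the support, it is within total variation distance $\eta$ of $\pi_w$ after $12nm\log(1/(\eta p_*))$ steps, where $p_*$ is the smallest positive value of $\pi_w$.
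  By \eqref{eq:pi},
  \begin{equation*}
    \log(1/p_*)\le2\beta N+nL\log\big(2/\tanh(\delta\Gamma)\big),
  \end{equation*}
  which is polynomial.
  Since the law of $\omega_0$ under $\pi$ is the diagonal of $\rho'$, this proves (i).

  To prove (ii), let $\mc Z_s$ and $\pi^s$ be the normalization and the measure in \eqref{eq:pi} for the potential $sV$, $s\in[0,1]$.
  This potential satisfies \eqref{eq:kappa}.
  We have $\mc Z_0=\prod_k2\cosh(\beta\Gamma_k)$ and $\mc Z_1=\tr G^L$.
  With $\tau:=1/\lceil\beta N\rceil$,
  \begin{equation*}
    \frac{\mc Z_{s+\tau}}{\mc Z_s}=\pi^s\Big(\exp\Big\{-\tau\delta\sum_tV(\omega_t)\Big\}\Big)
  \end{equation*}
  is the mean of a variable with values in $[1/e,e]$.
  By Hoeffding's inequality, polynomially many samples determine all the $1/\tau$ ratios within relative error $\epsilon\tau/10$, with probability at least $3/4$.

  \medskip
  \noindent\emph{Step 3.} State preparation.

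  Under $\pi$, the pair $(\omega_0,\omega_{L/2})$ has law $P(x,y)=G^{L/2}(x,y)^2/\tr G^L$.
  Therefore the vector
  \begin{equation*}
    \Psi:=\sum_{x,y\in\Omega}\sqrt{P(x,y)}\,|x,y\rangle
  \end{equation*}
  is a purification of $\rho'$.
  We prepare it by the method of \cite{GR}.
  For an initial substring $w$ of $(x,y)$, let $p_w$ be the conditional probability that the next spin is $+1$.
  Fix $\eta:=(\epsilon/n)^2/1000$.
  By Step 2 and Hoeffding's inequality, a polynomial time randomized algorithm returns $\hat p_w\in[0,1]$ with $|\hat p_w-p_w|\le\eta$, except with probability $\eta4^{-n}$.
  There are fewer than $4^n$ substrings.
  Hence, with probability at least $1-\eta$, a single random seed gives this accuracy for all of them.

  Draw the seed, so that $w\mapsto\hat p_w$ becomes a deterministic polynomial time function.
  For each of the $2n$ qubits in turn, compute $\hat p_w$ reversibly from the previous qubits, rotate the new qubit to $\sqrt{\hat p_w}\,|{+1}\rangle+\sqrt{1-\hat p_w}\,|{-1}\rangle$, and uncompute $\hat p_w$.
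  With the exact values $p_w$ this would produce $\Psi$.
  For a good seed each step adds an error of at most $\sqrt{2\eta}$ in norm, for a total of at most $\epsilon/10$.
  Discarding the second register proves (iii).
\end{proof}

\section{Transverse field systems: examples}
\label{s:4}

We verify \eqref{eq:kappa} for some models with non-summable interactions, and then discuss the sharpness of \eqref{eq:cond}.

\subsection{Sherrington-Kirkpatrick model}

Let
\begin{equation*}
  V(x)=-\frac1{\sqrt n}\sum_{k<l}g_{kl}x_kx_l-h\cdot x,
\end{equation*}
where the $g_{kl}$ are independent standard Gaussians and $h\in\bb R^n$ is arbitrary.
The Hessian is a Wigner matrix, so any $\kappa>2$ is admissible with probability tending to one.
Theorems~\ref{thm2} and~\ref{thm3} thus apply for $\beta<1/44$ and any transverse field, and for $\Gamma>80$ and any temperature.
The Hamiltonian is gapped, uniformly in $n$, for $\Gamma>4\sqrt2$.
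The constants are far from those expected for this model, whose predicted critical field at zero temperature is about $1.5$, see \cite{LMRW}.
As far as replica symmetry at $h=0$ is concerned, we claim no improvement on \cite{LRRS,MW}.

\subsection{Mixed $\boldsymbol p$-spin models}

Fix an integer $P\geq2$ and real numbers $\gamma_2,\dots,\gamma_P$, not all zero.
Let
\begin{equation*}
  V(x)=-\sum_{p=2}^P\frac{\gamma_p\sqrt{p!}}{n^{(p-1)/2}}\sum_{|S|=p}g_S\prod_{k\in S}x_k-h\cdot x,
\end{equation*}
with independent standard Gaussians $g_S$, and set $\sigma^2:=\sum_p\gamma_p^2p^2(p-1)^2$.
We claim that \eqref{eq:kappa} holds with $\kappa=5\sigma$, with probability at least $1-2e^{-n/5}$.

The argument is standard.
For $x\in\Omega$ and a unit vector $v$, the variable $v\cdot\nabla^2V(x)v$ is a centered Gaussian.
By the Cauchy-Schwarz inequality, its variance is at most
\begin{equation*}
  \sum_p\frac{\gamma_p^2\,p!}{n^{p-1}}\,p(p-1)\sum_{|S|=p}\ \sum_{k\neq l\in S}v_k^2v_l^2
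  \le\sum_p\frac{\gamma_p^2\,p!}{n^{p-1}}\,p(p-1)\,\frac{n^{p-2}}{(p-2)!}=\frac{\sigma^2}n .
\end{equation*}
Its absolute value therefore exceeds $5\sigma/2$ with probability at most $2e^{-25n/8}$.
The unit sphere has a $1/4$-net with at most $9^n$ points, and the norm of a symmetric matrix is at most twice the maximum of the absolute value of its quadratic form on this net.
A union bound over the net and over $x$ proves the claim, since $25/8-\log18>1/5$.

On this event the Hamiltonian is gapped for $\Gamma>10\sqrt2\sigma$.
If $110\sigma\beta\le1$ or $\Gamma\geq200\sigma$, the worldline dynamics has bounded relaxation time and the overlap concentrates.
In the same region, for fields of polynomial size, the Gibbs state can be prepared in polynomial time.

\subsection{Dipolar magnets}

Let the sites form a finite subset of $\bb Z^3$ and
\begin{equation*}
  V(x)=\frac12\sum_{k\neq l}J(k-l)x_kx_l,\qquad J(k)=\frac{|k|^2-3k_3^2}{|k|^5}.
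\end{equation*}
The kernel $J$ is not summable.
It is however smooth away from the origin, homogeneous of degree $-3$, and has zero mean on spheres.
Hence its truncation to $|k|>1$ is a bounded convolution operator on $L^2(\bb R^3)$ \cite[Ch.~II]{St}.
The matrix elements of this operator between the unit cubes centered at $k$ and $l$ differ from $J(k-l)$ by $O((1+|k-l|)^{-4})$, which is summable.
Thus \eqref{eq:kappa} holds with an absolute constant $\kappa$, whatever the shape or the dilution of the sample, and all the results of Section~\ref{s:2} apply.

\subsection{Curie-Weiss model}

Since $\tanh s\geq\frac34\min\{s,1\}$, condition \eqref{eq:cond} holds whenever
\begin{equation*}
  60\,\kappa\tanh(\beta\Gamma)\le\Gamma .
\end{equation*}
The constant $60$ cannot be replaced by any number smaller than one.
Indeed, take $V(x)=-n^{-1}\sum_{k<l}x_kx_l$ and $\Gamma_k=\Gamma$, so that \eqref{eq:kappa} holds with $\kappa=1$.
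For $\tanh(\beta\Gamma)>\Gamma$ this model is spontaneously magnetized \cite{CCIL}.
The variance of $\sum_kx_k$ under $\nu_\beta$ is then of order $n^2$, and the inequality of Corollary~\ref{cor} fails with any constant independent of $n$.

\end{document}
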